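\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dS}{\,{\rm d}S}

\title{On the failure of Payne's nodal conjecture for star-shaped and for
almost convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Payne's nodal conjecture is false for star-shaped domains of
$\R^N$, for every $N\ge3$: there is a strictly star-shaped domain with analytic
boundary whose second Dirichlet eigenfunction has a closed nodal surface. The
proof uses a radial Schr\"odinger operator and its approximation by thin radial
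obstacles. For each $\sigma\in(0,1)$ we also find a counterexample whose two
smallest principal curvatures satisfy $\kappa_1+\sigma\kappa_2>0$. Thus the
conjecture fails for mean convex domains, and the hypothesis $\kappa_1\ge0$,
under which it was recently proved, is sharp in this scale of conditions.
\end{abstract}

\section{Introduction}

Let $\Om\subset\R^N$ be a bounded domain, and let
$\la_1(\Om)<\la_2(\Om)\le\la_3(\Om)\le\dots$ be the eigenvalues of
\begin{equation}\label{evp}
\begin{aligned}
 -\Delta u&=\la u &&\text{in }\Om,\\
 u&=0 &&\text{on }\partial\Om .
\end{aligned}
\end{equation}
By Courant's theorem, an eigenfunction $u$ for $\la_2(\Om)$ has exactly two nodal
domains. We say that its nodal surface $\{x\in\Om:u(x)=0\}$ is \emph{closed} if
it is a compact subset of $\Om$. Payne \cite{Payne67} conjectured that this never
happens in the plane, and Yau \cite{Yau} asked about the higher dimensional
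analogue.

In \cite{Payne73}, Payne proved the conjecture for planar domains which are
symmetric about a line and convex in the perpendicular direction. Damascelli
\cite{Damascelli} extended this result to all dimensions, and circularly
symmetric domains are treated in \cite{Bobkov}. Melas \cite{Melas} and
Alessandrini \cite{Alessandrini} settled the case of convex planar domains, and
Jerison \cite{Jerison} that of long thin convex domains in $\R^N$. Very recently,
Sun \cite{Sun} proved the conjecture for every bounded convex domain in $\R^N$.

Some hypothesis on $\Om$ is necessary. A multiply connected planar counterexample
is given in \cite{HHN}, and Fournais \cite{Fournais} found counterexamples in all
dimensions. For $N\ge3$, Kennedy \cite{Kennedy} constructed one which is
homeomorphic to a ball. In these dimensions the hypothesis must therefore be
geometric, and one is led to ask how much of convexity is really needed. Its two
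standard weakenings are star-shapedness and mean convexity. The examples just
mentioned are built around a perforated spherical wall, and to our knowledge the
conjecture was undecided in both classes. Our first result answers the question
for star-shaped domains. We write $B_r(x)$ for the open ball of centre $x$ and
radius $r$, $B_r=B_r(0)$, and $\mathbf n$ for the outward unit normal.

\begin{theorem}\label{Theorem1}
Let $N\ge3$ and $\ep>0$. There is a domain $\Om\subset B_1\subset\R^N$ with real
analytic boundary such that
\[
 x\cdot\mathbf n(x)>0\ \text{ on }\partial\Om,\qquad |B_1\setminus\Om|<\ep,
\]
$\la_2(\Om)$ is simple, and the nodal surface of the second eigenfunction is
closed.
\end{theorem}

Next, let $\kappa_1\le\dots\le\kappa_{N-1}$ be the principal curvatures of
$\partial\Om$, with the sign that makes them positive for a ball. A smooth domain
is convex exactly when $\kappa_1\ge0$. We show that Sun's theorem breaks down as
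soon as $\kappa_1$ is allowed to be negative, even by an arbitrarily small
fraction of the next curvature.

\begin{theorem}\label{Theorem2}
Let $N\ge3$ and $\sigma\in(0,1)$. There is a bounded domain $\Om\subset\R^N$ with
smooth boundary such that
\begin{equation}\label{pinch}
 \kappa_1+\sigma\kappa_2>0\quad\text{on }\partial\Om,
\end{equation}
$\la_2(\Om)$ is simple, and the nodal surface of the second eigenfunction is
closed.
\end{theorem}

Condition \eqref{pinch} forces $\kappa_2>0$, so the boundary is strictly
two-convex and strictly mean convex. The two theorems are proved with different
domains; we do not obtain an example that is star-shaped and mean convex at once.

Lin and Ni \cite{LinNi} observed that a radial potential can make the second
eigenfunction on a ball radial. For Theorem \ref{Theorem1} we show that this can
be done with a potential $V$ for which $|x|^2V$ is nondecreasing. We then
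produce $V$ by homogenization, as in \cite{RauchTaylor,CioranescuMurat}, using
only radial needles that reach the outer boundary. For Theorem \ref{Theorem2} we
follow \cite{HHN,Fournais,Kennedy} in feeding a ball through many small openings.
The surrounding shell of those papers is incompatible with \eqref{pinch}. We
replace it by a second ball, joined to the first by thin handles, and we balance
the handles by a fixed point argument.

Section 2 contains a criterion for a closed nodal surface, a convergence result
and a maximum principle. Theorem \ref{Theorem1} is proved in Section 3. In
Section 4 we prove Theorem \ref{Theorem2} and list some questions that remain
open.

\section{Preliminary}

Throughout, $N\ge3$, $u^\pm=\max\{\pm u,0\}$, and functions in $H^1_0(\Om)$ are
extended by zero. For a bounded open set $\Om$ and a bounded function $V\ge0$, we
denote by $\la_i(\Om,V)$ the Dirichlet eigenvalues of $-\Delta+V$, and we put
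\[
 E(u)=\int|\nabla u|^2\dx,\qquad E_V(u)=E(u)+\int Vu^2\dx .
\]
We recognize closed nodal surfaces by the following well known criterion.

\begin{lemma}\label{criterion}
Let $u$ be a second eigenfunction of \eqref{evp} on a domain
$\Om\supset\overline{B_\rho}$. If
\begin{equation}\label{sign}
 u(0)<0\quad\text{and}\quad u>0\ \text{ on }\partial B_\rho,
\end{equation}
then $u>0$ in $\Om\setminus B_\rho$. In particular, the nodal surface is closed.
\end{lemma}

\begin{proof}
The set $\{u<0\}$ is connected by Courant's theorem, so it lies in $B_\rho$.
Hence $u$ is nonnegative and superharmonic in $\Om\setminus\overline{B_\rho}$. A
zero there would make $u$ vanish on an open set, which is impossible because $u$
is analytic in $\Om$.
\end{proof}

The next proposition is the standard fact that $\Gamma$-convergence of
equicoercive quadratic forms implies convergence of their spectra; see Chapter 3
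of \cite{Attouch} and Chapter 13 of \cite{DalMaso}. Its last assertion follows
from interior elliptic estimates.

\begin{proposition}\label{convergence}
Let $\Om$ and $\Om_n$, $n\ge1$, be nonempty open subsets of a ball $D$, and let
$V\ge0$ be bounded. Assume the following.
\begin{itemize}
\item[\rm(i)] If $u_n\in H^1_0(\Om_n)$ and $u_n\rightharpoonup u$ in $H^1_0(D)$
along a subsequence, then $u\in H^1_0(\Om)$ and $E_V(u)\le\liminf E(u_n)$ along
that subsequence.
\item[\rm(ii)] For every $\varphi\in C_c^\infty(\Om)$ there are
$\varphi_n\in H^1_0(\Om_n)$ with $\varphi_n\to\varphi$ in $L^2(D)$ and
$\limsup E(\varphi_n)\le E_V(\varphi)$.
\end{itemize}
Then $\la_i(\Om_n)\to\la_i(\Om,V)$ for every $i$. If $\la_2(\Om,V)$ is simple,
then so is $\la_2(\Om_n)$ for large $n$, and the normalized second eigenfunctions
converge in $L^2(D)$ after a choice of signs. The convergence is locally uniform
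in any ball which lies in $\Om$ and in all $\Om_n$, and on which $V=0$.
\end{proposition}

We also need the maximum principle for sets of small measure (compare
\cite{BerestyckiNirenberg}).

\begin{lemma}\label{maximum}
Let $G$ be a bounded open set and let $0<\la\le N(|B_1|/|G|)^{2/N}$. If
$u\in C^2(G)\cap C(\overline G)$ and $-\Delta u=\la u$ in $G$, then
$\sup_Gu^\pm\le2\sup_{\partial G}u^\pm$.
\end{lemma}

\begin{proof}
Let $v\in H^1_0(G)$ solve $-\Delta v=1$. Talenti's comparison theorem
\cite{Talenti} gives $0\le v\le\frac1{2N}(|G|/|B_1|)^{2/N}$. With $M=\sup_Gu^+$,
the function $u-\la Mv$ is subharmonic and does not exceed $u$. Therefore
$M\le\sup_{\partial G}u^++M/2$. The same argument applies to $-u$.
\end{proof}

Finally, let $\nu=N/2-1$ and let $j_\mu$ be the first positive zero of the Bessel
function $J_\mu$, so that $\la_1(B_1)=j_\nu^2$ and $\la_2(B_1)=j_{\nu+1}^2$. For
the rest of the paper we fix
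\[
 k\in(j_\nu,j_{\nu+1}),\qquad r_0=j_\nu/k<1,\qquad
 h(x)=\frac{|x|^{-\nu}J_\nu(k|x|)}{J_\nu(k)} .
\]
Then $-\Delta h=k^2h$, and $h=1$ on $\partial B_1$. Since the zeros of $J_\nu$ and
$J_{\nu+1}$ interlace,
\begin{equation}\label{hsign}
 h(x)<0\ \text{ for }|x|<r_0,\qquad h(x)>0\ \text{ for }r_0<|x|\le1 .
\end{equation}

\section{A star-shaped counterexample}

For $c>0$, let $V_c(x)=0$ if $|x|\le1$ and $V_c(x)=c|x|^{-2}$ if $|x|>1$. We
begin with the limit problem.

\begin{lemma}\label{radial}
There are $c>0$ and $R>1$ such that $\la_2(B_R,V_c)=k^2$, this eigenvalue is
simple, and it has an eigenfunction which equals $h$ in $B_1$.
\end{lemma}

\begin{proof}
Let $Y$ be a spherical harmonic of degree $\ell$. The function
$r^{-\nu}y(\log r)Y(\theta)$ solves $-\Delta u+V_cu=k^2u$ away from the origin
exactly when
\begin{equation}\label{ode}
 y''(t)=\big((\nu+\ell)^2+c\,\mathbf 1_{\{t>0\}}-k^2e^{2t}\big)\,y(t).
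\end{equation}
For $\ell=0,1$, let $y_\ell$ be the $C^1$ solution which equals
$J_{\nu+\ell}(ke^t)/J_{\nu+\ell}(k)$ for $t\le0$. On $(-\infty,0]$ the function
$y_0$ has exactly one zero and $y_1$ is positive. Moreover $y_\ell(0)=1$, and
$y_\ell'(0)$ does not depend on $c$.

Take $M>2\max_\ell|y_\ell'(0)|$ and $c=M^2+k^2e^2$. On $(0,1)$ we have
$y_\ell''\ge M^2y_\ell$ as long as $y_\ell>0$. By variation of constants,
\[
 y_\ell(t)\ge\cosh Mt-\tfrac12\sinh Mt\ge\tfrac14e^{Mt},\qquad 0\le t\le1 .
\]
The Wronskian $W=y_0y_1'-y_0'y_1$ satisfies $W'=(N-1)y_0y_1$, and $W(0)$ does not
depend on $M$. We can therefore fix $M$ so large that $W(1)>0$.

Solutions of \eqref{ode} oscillate for large $t$, so $y_0$ has a first positive
zero $T$, and $T>1$. Suppose that $y_1$ has a first zero $t_1\le T$. Then
$t_1>1$ and $W$ increases on $[1,t_1]$, so that
$0<W(t_1)=y_0(t_1)y_1'(t_1)\le0$. This contradiction shows that $y_1>0$ on
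$(-\infty,T]$.

Put $R=e^T$. The function $y_0$ vanishes at $T$ and exactly once before $T$. By
Sturm's theorem, $k^2$ is the second radial eigenvalue of $-\Delta+V_c$ in $B_R$.
Since $y_1>0$ on $(-\infty,T]$, all eigenvalues of degree $\ell=1$ exceed $k^2$,
and hence so do all those of degree $\ell\ge2$. The lemma follows.
\end{proof}

We keep these values of $c$ and $R$. Let $S=\partial B_1$. The next lemma
provides the test functions of Cioranescu and Murat \cite{CioranescuMurat} on
$S$.

\begin{lemma}\label{caps}
There are nonempty closed sets $K_n\subset S$ with $|K_n|\to0$, Lipschitz
functions $w_n:S\to[0,1]$ vanishing on $K_n$, and uniformly bounded functions
$f_n$ such that
\begin{itemize}
\item[\rm(i)] $-\Delta_Sw_n=f_n$ weakly in $S\setminus K_n$, and
$f_n\rightharpoonup c$ weakly$^*$ in $L^\infty(S)$;
\item[\rm(ii)] $w_n\rightharpoonup1$ in $H^1(S)$;
\item[\rm(iii)] $\int_Sg|\nabla w_n|^2\to c\int_Sg$ for every $g\in C(S)$.
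\end{itemize}
\end{lemma}

\begin{proof}
Let $\delta=1/n$ and let $\{z_i\}$ be a maximal $\delta$-separated subset of $S$
for the geodesic distance. The Voronoi cell $Q_i$ of $z_i$ contains the open cap
$C_i$ of centre $z_i$ and radius $\delta/2$, and it lies within distance $\delta$
of $z_i$. Hence the numbers $c_i=c|Q_i|/|C_i|$ are bounded independently of $n$.
Put $f_n=\sum_ic_i\mathbf 1_{C_i}$. This function has mean $c$ on each $Q_i$, so
it converges weakly$^*$ to $c$.

Define $v_i$ on $(0,\delta/2]$ by
\[
 v_i(\delta/2)=1,\qquad
 v_i'(s)=\frac{c_i}{(\sin s)^{N-2}}\int_s^{\delta/2}(\sin t)^{N-2}\,{\rm d}t .
\]
It is increasing, and $v_i(0+)=-\infty$ because $N\ge3$. Let
$w_n(\theta)=v_i^+(\operatorname{dist}(\theta,z_i))$ in $C_i$, let $w_n=1$ outside
the caps, and let $K_n=\{w_n=0\}$. Since $v_i'(\delta/2)=0$, the function $w_n$ is
$C^1$ across $\partial C_i$, and (i) follows.

Fix $\beta\in(0,1/2)$. For $s\ge\beta\delta$ we have
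$v_i(s)\ge1-C\beta^{2-N}\delta^2$, while the caps of radius $\beta\delta$ have
total measure at most $C\beta^{N-1}$. Thus $w_n\to1$ in $L^2(S)$ and
$|K_n|\to0$. For $g\in C^1(S)$, testing (i) with $gw_n$ gives
\[
 \int_Sg|\nabla w_n|^2=\int_Sgf_nw_n-\int_Sw_n\nabla w_n\cdot\nabla g .
\]
The choice $g=1$ shows that $w_n$ is bounded in $H^1(S)$, which proves (ii). The
right-hand side then tends to $c\int_Sg$, and (iii) follows by density.
\end{proof}

We now remove from $B_R$ the radial needles over $K_n$, and set
\[
 \Om_n=B_R\setminus\{r\theta:\ r\ge1,\ \theta\in K_n\}.
\]
Each $\Om_n$ is open, contains $B_1$, and is star-shaped with respect to the
origin.

\begin{lemma}\label{needles}
The sets $\Om_n$ satisfy the hypotheses of Proposition \ref{convergence} with
$\Om=D=B_R$ and $V=V_c$.
\end{lemma}

\begin{proof}
Extend $w_n$ and $f_n$ as homogeneous functions of degree zero, and let
$\mathcal A=\{1/2<|x|<R\}$. By Lemma \ref{caps},
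$-\Delta w_n=f_n|x|^{-2}$ outside the cone over $K_n$. In $L^2(\mathcal A)$ we
have $w_n\to1$ and $\nabla w_n\rightharpoonup0$, and
\begin{equation}\label{strange}
 \int_{\mathcal A}g|\nabla w_n|^2\dx\to c\int_{\mathcal A}g|x|^{-2}\dx,
 \qquad g\in C(\overline{\mathcal A}).
\end{equation}

Let $u_n\in H^1_0(\Om_n)$ converge weakly to $u$ in $H^1_0(B_R)$, and let
$\psi\in C_c^\infty(\{1<|x|<R\})$. We may test the equation for $w_n$ with
$\psi u_n$. As $u_n\to u$ in $L^2$, we get
\[
 \int\psi\nabla u_n\cdot\nabla w_n\dx
 =\int\frac{f_n\psi u_n}{|x|^2}\dx-\int u_n\nabla\psi\cdot\nabla w_n\dx
 \to\int V_c\psi u\dx .
\]
Integrate the inequality $|\nabla u_n|^2\ge2\nabla u_n\cdot X_n-|X_n|^2$, where
$X_n=\nabla u+\psi\nabla w_n$, and use \eqref{strange}. This gives
\[
 \liminf E(u_n)\ge E(u)+\int V_c(2\psi u-\psi^2)\dx .
\]
Letting $\psi\to u$ in $L^2(\{1<|x|<R\})$, we obtain hypothesis (i).

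Let $\varphi\in C_c^\infty(B_R)$ and $\beta\in(0,1/2)$. Choose a smooth function
$0\le\chi\le1$ with $\chi=0$ in $B_{1-\beta}$ and $\chi=1$ outside $B_1$. The
Lipschitz function $\varphi_n=\varphi-\chi\varphi(1-w_n)$ vanishes outside
$\Om_n$, so it belongs to $H^1_0(\Om_n)$. It tends to $\varphi$ in $L^2$, and by
\eqref{strange},
\[
 E(\varphi_n)\to E(\varphi)+c\int\chi^2\varphi^2|x|^{-2}\dx
 \le E_{V_c}(\varphi)+C\beta .
\]
A diagonal sequence with $\beta\to0$ gives hypothesis (ii).
\end{proof}

\noindent{\bf Proof of Theorem \ref{Theorem1}.}
Fix $\rho\in(r_0,1)$. By \eqref{hsign}, the eigenfunction of Lemma \ref{radial}
satisfies \eqref{sign}. By Lemma \ref{needles} and Proposition \ref{convergence},
we can fix $n$ so large that $\la_2(\Om_n)$ is simple, its eigenfunction satisfies
\eqref{sign}, and $|B_R\setminus\Om_n|<\ep R^N$.

It remains to smooth the boundary. Let
$q_m(\theta)=\min\{R,1+m\operatorname{dist}(\theta,K_n)\}$. For $m\ge3$, choose a
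polynomial $p_m$ with $q_m-2/m<p_m<q_m-1/m$ on $S$, and put
\[
 U_m=\{r\theta:\ \theta\in S,\ 0\le r<p_m(\theta)\}\subset\Om_n .
\]
The boundary of $U_m$ is an analytic radial graph, so $x\cdot\mathbf n>0$ on it.
The open sets $\{r<q_m(\theta)-2/m\}\subset U_m$ increase to $\Om_n$. Hence every
compact subset of $\Om_n$ lies in $U_m$ for large $m$, and Proposition
\ref{convergence} applies with $V=0$. For large $m$, therefore, $\la_2(U_m)$ is
simple, its eigenfunction satisfies \eqref{sign}, and
$|B_R\setminus U_m|<\ep R^N$. By Lemma \ref{criterion}, $\Om=R^{-1}U_m$ has all
the required properties. \qed

\section{An almost convex counterexample}

Fix $\sigma\in(0,1)$. We first attach a thin cylinder to a ball without violating
\eqref{pinch}. The construction is a version of the necks used by Lawson and
Michelsohn \cite{LawsonMichelsohn} for positive mean curvature.

\begin{lemma}\label{neck}
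Let $B$ be a ball, $y\in\partial B$ and $\eta>0$. Let $Z_\ep$ be the
$\ep$-neighbourhood of the outward normal ray at $y$. For all small $\ep>0$ there
is a smooth domain which contains $B$, satisfies \eqref{pinch}, and coincides with
$B\cup Z_\ep$ outside a compact subset of $B_\eta(y)$.
\end{lemma}

\begin{proof}
Let $z$ be the coordinate along the normal line and $s$ the distance from it, so
that $B=\{s^2+z^2<a^2\}$. Consider a hypersurface of revolution $z=g(s)$, with the
domain below it, and write $g'=-\tau/\sqrt{1-\tau^2}$, where $0<\tau<1$. Its
principal curvatures are $\tau'$ and, with multiplicity $N-2$, $\tau/s$. Hence
\eqref{pinch} holds wherever
\begin{equation}\label{monotone}
 (s^\sigma\tau)'>0 .
\end{equation}
The sphere $\partial B$ corresponds to $\tau=s/a$.

The hypersurface given by $s=1$ for $z\ge0$ and by $s=1+e^{1/z}$ for $z<0$ is
smooth. Near $z=0$ its curvatures are close to those of the cylinder. So there is
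$s_0>1$ such that its part $1<s\le s_0$ is a graph as above, with a function
$\tau_0$ that satisfies \eqref{monotone} and $1/2\le\tau_0<1$. Fix
$\tau_1\in(\tau_0(s_0),1)$ and a small $b\in(0,a/2)$.

Let $F_1(s)=s^\sigma\tau_0(s/\ep)$ on $(\ep,\ep s_0]$, and extend it smoothly to
$(\ep,b]$ so that $F_1'>0$ and $F_1<\tau_1(\ep s_0)^\sigma$. Let
$F_2(s)=s^{1+\sigma}/a$. If $\ep$ is small, then $F_1\ge2F_2$ on $(\ep,\ep s_0]$
and $F_1<F_2$ on $[b/2,b]$. Both functions are smaller than $\tau_1s^\sigma$ on
$[\ep s_0,b]$. Put
\[
 F=\tfrac12\big(F_1+F_2+\omega(F_1-F_2)\big),
\]
where $\omega$ is smooth and convex, and $\omega(t)=|t|$ outside a sufficiently
short interval around $0$. Then $F'>0$ and $F\ge F_2$. Moreover $F=F_1$ on
$(\ep,\ep s_0]$, $F=F_2$ on $[b/2,b]$, and $F\le\tau_1s^\sigma$ on $[\ep s_0,b]$.

Take $\tau=s^{-\sigma}F$ and $g(b)=\sqrt{a^2-b^2}$. The graph of $g$ satisfies
\eqref{monotone} and lies on $\partial B$ for $b/2\le s\le b$. It does not enter
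$B$, because $\tau\ge s/a$. Over $(\ep,\ep s_0]$ it is a dilated and translated
copy of the hypersurface above, so it continues smoothly as the cylinder $s=\ep$.
Its height is at most $Cb$, with $C$ independent of $b$ and $\ep$. It therefore
lies in $B_{\eta/2}(y)$ if $b$ is small enough.
\end{proof}

Next we fix the data of the construction. Let $B=B_1$, and let $B'$ be a ball of
radius $r_0$ whose closure does not meet $\overline B$. The first three
eigenvalues of $B\cup B'$ are
\[
 j_\nu^2<k^2<j_{\nu+1}^2,
\]
and its second eigenfunction is the first eigenfunction of $B'$. Let $m_0>0$ be so
small that Lemma \ref{maximum} applies whenever $|G|\le m_0$ and
$0<\la\le j_{\nu+1}^2$. Choose $\rho\in(r_0,1)$ and a ball $B''\Subset B'$ with
\[
 |B\setminus B_\rho|+|B'\setminus B''|<m_0/2 .
\]

For $\la\in(j_\nu^2,j_{\nu+1}^2)$, let $P_\la$ be the Poisson kernel of
$\Delta+\la$ in $B$. It is continuous in $(\la,x,y)$ for $x\in\overline B$,
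$y\in\partial B$, $x\ne y$, and every solution $u\in C(\overline B)$ of
$-\Delta u=\la u$ in $B$ satisfies
\begin{equation}\label{poisson}
 u(x)=\int_{\partial B}P_\la(x,y)u(y)\dS(y).
\end{equation}
Apply this to $h$, and approximate the integral by a Riemann sum, uniformly on
$\overline{B_\rho}$. In view of \eqref{hsign}, we obtain distinct points
$y_1,\dots,y_m\in\partial B$ and weights $\alpha_i>0$ with $\sum_i\alpha_i=1$ such
that
\begin{equation}\label{hstar}
 h_*=\sum_{i=1}^m\alpha_iP_{k^2}(\cdot,y_i)\quad\text{satisfies \eqref{sign}}.
\end{equation}
Fix $d\in(0,1)$ with $|B_d|<m_0/2$ and $|y_i-y_j|>2d$ for $i\ne j$.

Since $N\ge3$, there are pairwise disjoint smooth embedded arcs $\gamma_i$ joining
$y_i$ to $\partial B'$, which meet $\overline B\cup\overline{B'}$ only at their
endpoints and are straight and normal to the spheres near these endpoints. Choose
$l>0$ such that each $\gamma_i$ begins with the segment
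$\{zy_i:1\le z\le1+3l\}$. Fix $\chi\in C_c^\infty((1+l,1+2l))$ with $0\le\chi\le1$
and with $\chi=1$ at exactly one point.

Now let $0<\eta<\min\{d/2,l\}$ be small, and let $\ep=\ep(\eta)\le\eta$ be
sufficiently small. We join $B$ to $B'$ by the tubes of radius $\ep$ around the
arcs $\gamma_i$, using Lemma \ref{neck} at both ends. For $t$ in the simplex
\[
 \Sigma=\Big\{t\in[0,1]^m:\ \sum_it_i=1\Big\}
\]
we narrow the $i$th tube along its initial segment, giving it the radius
\[
 \varrho_i(z)=\ep\sqrt{1-(1-t_i)\chi(z)},\qquad 1+l\le z\le1+2l .
\]
Let $\Om_t$ be the resulting open set. It is the disjoint union of $B$, $B'$ and
$m$ handles $H_1,\dots,H_m$, whose total volume tends to zero with $\eta$. We
assume that this volume is less than $m_0/2$. If $t_i=0$, then $H_i$ is pinched
off at one point. As some $t_i$ is positive, $\Om_t$ is connected. It satisfies an
exterior cone condition, so its eigenfunctions are continuous up to the boundary.

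If all $t_i$ are positive, then $\Om_t$ is smooth and satisfies \eqref{pinch}.
Indeed, on a tube of radius $\ep$, $N-2$ principal curvatures equal $1/\ep$ and
the remaining one is bounded independently of $\ep$. On the narrowed part,
\eqref{pinch} amounts to $\varrho_i\varrho_i''<\sigma(1+\varrho_i'^2)$, and
\[
 \varrho_i\varrho_i''\le\tfrac12(\varrho_i^2)''\le\tfrac12\ep^2\max|\chi''|<\sigma .
\]

Proposition \ref{convergence}, with $V=0$ and limit $B\cup B'$, applies along any
sequence of parameters $(\eta,t)$ with $\eta\to0$. Hence, for small $\eta$ and all
$t\in\Sigma$, the eigenvalue $\la_2(\Om_t)$ is simple and has a normalized
eigenfunction $u_t$ which is positive on $\overline{B''}$. Also
$\la_2(\Om_t)\to k^2$ as $\eta\to0$, uniformly in $t$. On $\partial B$ the
function $u_t$ vanishes outside the caps $\Gamma_i=\partial B\cap B_\eta(y_i)$. We
put
\[
 a_i(t)=\int_{\Gamma_i}|u_t|\dS,\qquad A(t)=\sum_{i=1}^ma_i(t).
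\]
Note that $A(t)>0$, since otherwise $u_t$ would vanish in $B$ by \eqref{poisson},
and hence in all of $\Om_t$.

\begin{lemma}\label{shares}
There is a constant $C$ such that, for all small $\eta$,
\begin{itemize}
\item[\rm(i)] the functions $a_i$ are continuous on $\Sigma$;
\item[\rm(ii)] $\int_{\partial B}u_t^-\dS\le C\eta^{N-1}A(t)$ for all
$t\in\Sigma$;
\item[\rm(iii)] $a_i(t)\le C\eta^{N-1}A(t)$ whenever $t_i=0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $t^n\to t$. Every compact subset of $\Om_t$ lies in $\Om_{t^n}$ for large
$n$. A weak limit of functions in $H^1_0(\Om_{t^n})$ vanishes almost everywhere
outside $\Om_t$. It belongs to $H^1_0(\Om_t)$, because $\partial\Om_t$ is smooth
except at finitely many points, which have zero capacity. By Proposition
\ref{convergence} and our choice of sign, $u_{t^n}\rightharpoonup u_t$ in $H^1$.
The trace map $H^1(B)\to L^2(\partial B)$ is compact, so $a_i(t^n)\to a_i(t)$.

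(ii) Let $G=\Om_t\setminus(\overline{B_\rho}\cup\overline{B''})$, so that
$|G|\le m_0$. We have $u_t^-=0$ on $\partial\Om_t\cup\partial B''$, and
$|u_t|\le CA(t)$ on $\partial B_\rho$ by \eqref{poisson}. Lemma \ref{maximum}
gives $u_t^-\le2CA(t)$ in $G$. It remains to integrate over the caps $\Gamma_i$,
whose total area is of order $\eta^{N-1}$.

(iii) Let $H_i^0$ be the part of $H_i$ between $\partial B$ and the pinching
point, and let $G=(B\cap B_d(y_i))\cup H_i^0$. This set is open, $|G|\le m_0$, and
\[
 \partial G\cap\Om_t\subset B\cap\partial B_d(y_i).
\]
The points of $B\cap\partial B_d(y_i)$ are at distance at least $d/2$ from all the
caps $\Gamma_j$, so $|u_t|\le CA(t)$ there by \eqref{poisson}. Lemma \ref{maximum}
gives $|u_t|\le2CA(t)$ in $G$, and we integrate over $\Gamma_i$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{Theorem2}.}
Take $\eta$ so small that $C\eta^{N-1}<\min_i\alpha_i$, and let
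$\Phi_i(t)=a_i(t)/A(t)$. By Lemma \ref{shares}, $\Phi:\Sigma\to\Sigma$ is
continuous and
\begin{equation}\label{face}
 \Phi_i(t)<\alpha_i\quad\text{whenever }t_i=0 .
\end{equation}
Put $b_i=(\alpha_i-\Phi_i)^+$ and $b=\sum_ib_i$. By Brouwer's theorem, the map
\[
 t\mapsto\Big(\frac{t_i+b_i(t)}{1+b(t)}\Big)_{i=1}^m
\]
has a fixed point $t\in\Sigma$. At this point $t_ib(t)=b_i(t)$ for every $i$.
Since $\sum_i\Phi_i=\sum_i\alpha_i$, there is an index $i$ with
$\Phi_i(t)\ge\alpha_i$. For this index $b_i(t)=0$, and $t_i>0$ by \eqref{face}.
Hence $b(t)=0$, which means that $\Phi(t)=(\alpha_1,\dots,\alpha_m)$. Using
\eqref{face} again, we see that all $t_i$ are positive. Thus $\Om_t$ is a smooth
domain satisfying \eqref{pinch}.

For this choice of $t=t(\eta)$, the measure $A(t)^{-1}|u_t|\dS$ gives mass
$\alpha_i$ to $\Gamma_i$. By Lemma \ref{shares}(ii), it differs from
$A(t)^{-1}u_t\dS$ by at most $2C\eta^{N-1}$ in total variation. As $\eta\to0$, the
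cap $\Gamma_i$ shrinks to $y_i$ and $\la_2(\Om_t)\to k^2$. It follows from
\eqref{poisson} that
\[
 A(t)^{-1}u_t\to h_*\quad\text{uniformly on }\overline{B_\rho}.
\]
By \eqref{hstar}, $u_t$ satisfies \eqref{sign} for small $\eta$, and Lemma
\ref{criterion} shows that its nodal surface is closed. \qed

\medskip
We close with some questions which these constructions leave unanswered.

\begin{remark}[Open problems]\leavevmode
\begin{enumerate}
\item Does Payne's conjecture hold for domains which are both star-shaped and
mean convex? The needles of Section 3 have negative mean curvature, and the
handles of Section 4 destroy star-shapedness.
\item The domain of Theorem \ref{Theorem2} has many handles. Is there a
counterexample which satisfies \eqref{pinch} and is diffeomorphic to a ball?
\item Do Theorems \ref{Theorem1} and \ref{Theorem2} hold for the $p$-Laplacian
for every $p\in(1,\infty)$? Our proofs use linearity, through separation of
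variables and the Poisson formula.
\end{enumerate}
\end{remark}

\end{document}
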